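\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathbf 1}
\newcommand{\Lap}{\mathcal L}
\newcommand{\Pp}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\out}{\operatorname{out}}
\renewcommand{\o}{\boldsymbol o}

\begin{document}

\title{Activated Random Walks at Criticality:\\ Non-fixation for Finite Sleep Rates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Cabezas, Rolla and Sidoravicius conjectured that Activated Random Walks do not
fixate at the critical density, and proved this for infinite sleep rate. We
prove it for all finite sleep rates and all nearest-neighbor jump distributions
on $\Z^d$, except for symmetric walks in dimension four. For symmetric walks
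the initial state is i.i.d., non-constant, with finite moments. For biased
walks it can be any ergodic state, and we also obtain the density conjecture in
every dimension.
\end{abstract}

\section{Introduction}

This paper is about the Activated Random Walk (ARW) model exactly at its
absorbing-state phase transition. We show that the critical density belongs to
the active phase.

In the ARW, particles on $\Z^d$ are either active or sleeping. They start
active, in an ergodic configuration $\eta$ of finite density $\mu$. An active
particle jumps at rate $1$, with increments of law $p$, and falls asleep at
rate $\lambda$ when it is alone. A sleeping particle stays put until another
particle arrives and wakes it. The system \emph{fixates} if each site changes
its state only finitely often. There is a critical density $\mu_c$, depending
only on $p$ and $\lambda$, with fixation below it and no fixation above
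it~\cite{RSZ19}.

Cabezas, Rolla and Sidoravicius~\cite{CRS14} conjectured that there is no
fixation at $\mu=\mu_c$. They proved this for $\lambda=\infty$, where
$\mu_c=1$. With an argument from discussions with Hoffman, they also proved it
for totally asymmetric walks on $\Z$, where $\mu_c=\frac{\lambda}{1+\lambda}$.
Both cases have since been studied in finer detail, see \cite{BP26} and
\cite{CR20} respectively. On $\Z$ it is now known that $\mu_c$ is the limiting
density of the driven-dissipative system~\cite{HJJ24,For25}. This statement is
called the density conjecture; see~\cite{JJM26} for later developments. As far
as we know, non-fixation at $\mu_c$ for finite $\lambda$ has remained open for
all walks that are not directed, even on $\Z$.

We prove the conjecture of~\cite{CRS14} for biased walks in every dimension
(Theorem~\ref{thm:biased}), and for symmetric walks in every dimension $d\ne4$
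(Theorem~\ref{thm:sym}). Symmetric walks on $\Z^4$ are not covered. Since the
value of $\mu_c$ is unknown, the proofs start from a system that fixates and
show that it has room for a positive density of additional particles.

Section~\ref{s:tools} sets up the site-wise construction and proves two
identities for the effect of one added particle.

Section~\ref{s:biased} treats biased walks, including the density conjecture.

Section~\ref{s:sym} treats symmetric walks. The extra room comes from density
fluctuations if $d\le3$, and from sites that are never visited if $d\ge5$.

Section~\ref{s:criterion} proves the finite-size criterion used in
Section~\ref{s:sym}, and ends with the remaining cases.

Throughout, $0<\lambda<\infty$, and $p$ is supported on the nearest neighbors
of the origin $\o$, with $p(e_i)+p(-e_i)>0$ for each $i$. The walk is
\emph{biased} if $p$ has non-zero mean, and otherwise it is \emph{symmetric}.
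Constants $c,C>0$ may change from line to line.

\section{Odometers, added particles, and unvisited sites}
\label{s:tools}

Put $s=\frac{\lambda}{1+\lambda}$. Each site $x$ carries \emph{arrows}
$\xi_{x,1},\xi_{x,2},\dots$ with $\Pb[\xi_{x,k}=y]=p(y-x)$, and Bernoulli$(s)$
\emph{marks} $\omega_{x,0},\omega_{x,1},\dots$. They are independent of each
other and of $\eta$, and $\tau$ denotes the whole collection. A site that has
toppled $k$ times is \emph{unstable} if it holds more than $\omega_{x,k}$
particles. Its next toppling sends one particle to $\xi_{x,k+1}$. This is the
construction of~\cite{RS12}, where $\omega_{x,k}$ records whether a sleep
instruction lies between the $k$-th and the $(k+1)$-st jump instructions.

For $v:\Z^d\to\{0,1,\dots\}$, let $J_v(x)=\#\{(y,k):k\le v(y),\ \xi_{y,k}=x\}$.
As in~\cite{HJJ24}, we call $v$ \emph{stable} at $x$ if
\[
\eta(x)+J_v(x)-v(x)\le\omega_{x,v(x)}.
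\]
The left side is allowed to be negative. Toppling the unstable sites of a
finite set $\Lambda$, in any order, ends with the same \emph{odometer}
$u_\Lambda=u_\Lambda[\eta]$. This is the least function that is stable on
$\Lambda$. More generally, if $\partial Q$ is the outer boundary of a finite
set $Q$, then
\begin{equation}\label{eq:comp}
v\text{ stable on }Q,\quad v\ge u_\Lambda\text{ on }\partial Q
\qquad\Longrightarrow\qquad v\ge u_\Lambda\text{ on }Q .
\end{equation}
Indeed, the first toppling in $Q$ to exceed $v$ would occur at a site that is
not unstable. The odometer increases with $\eta$ and $\Lambda$, and decreases
with the marks. Let $u=\lim_{\Lambda\uparrow\Z^d}u_\Lambda$.

\begin{theorem}[\cite{RS12,RSZ19}]\label{thm:known}
For ergodic $\eta$, either a.s.\ $u$ is finite everywhere and the system
fixates, or a.s.\ $u\equiv\infty$ and it does not. There is
$\mu_c=\mu_c(p,\lambda)$ such that the first case holds if $\mu<\mu_c$ and the
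second holds if $\mu>\mu_c$.
\end{theorem}

We also use that $\mu_c\le1$ always~\cite{AGG10,She10}, and that $\mu_c<1$ for
biased walks~\cite{Tag16,RT18}.

We will often topple sites by force. Let $\ell$ be the odometer of a procedure
that reads only the arrows it uses. Deleting the first $\ell(x)$ arrows and
marks at each $x$ leaves a collection $\Theta_\ell\tau$, which is distributed
as $\tau$ and is independent of the deleted part. From the definition,
\begin{equation}\label{eq:shift}
\eta+J_\ell-\ell\le\eta',\quad v\text{ stable for }(\eta',\Theta_\ell\tau)
\quad\Longrightarrow\quad \ell+v\text{ stable for }(\eta,\tau).
\end{equation}

For the next two lemmas, fix a finite $\Lambda$ and a deterministic $\eta\ge0$.
Let $I[\eta]=J_{u_\Lambda[\eta]}$ be the field of arrivals. Let $I[\eta,D]$ be
the same field after all marks on $D\subseteq\Lambda$ are set to $0$. Write
$\out(f)=\sum_{z\notin\Lambda}f(z)$, so that
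$R[\eta]=\sum_{x\in\Lambda}\eta(x)-\out(I[\eta])$ is the number of particles
retained in $\Lambda$. The first lemma is a standard use of forced topplings,
compare~\cite{RSZ19,For25}.

\begin{lemma}\label{lem:add}
We have $I[\eta]\le I[\eta,D]\le I[\eta+\I_D]$. For $\zeta\ge0$ on $\Lambda$ we
have $I[\eta+\zeta]\le\Xi+I'$. Here $\Xi$ counts the arrivals of independent
walks, one from each particle of $\zeta$, stopped on leaving $\Lambda$, and
$I'$ is distributed as $I[\eta]$ and independent of these walks. In particular
$R[\eta+\zeta]$ stochastically dominates $R[\eta]$.
\end{lemma}

\begin{proof}
Marks are at most $1$, so a function that is stable for $\eta+\I_D$ is stable
for $\eta$ with no marks on $D$. For the second claim, force the particles of
$\zeta$ to follow the arrows out of $\Lambda$, and apply~\eqref{eq:shift}.
\end{proof}

An added particle can make its first jump before the others move. At a site
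without marks it can equally well make that jump after they have finished. The
next lemma records both descriptions. Abbreviate $I=I[\eta]$,
$I^y=I[\eta+\delta_y]$ and $I_D^y=I[\eta+\delta_y,D]$, where a particle added
outside $\Lambda$ has no effect. Let
\[
U=U[\eta]=\{x\in\Lambda:\eta(x)+I(x)=0\}
\]
be the set of \emph{unvisited} sites.

\begin{lemma}[Exchange]\label{lem:exch}
For $y\in D\subseteq\Lambda$ and every function $F\ge0$,
\begin{align}
\E F(I,I_D^y)&=\sum_zp(z-y)\,\E F(I,\delta_z+I_D^z),\label{eq:last}\\
\E F(I^y,I_D^y)&=\sum_zp(z-y)\,\E\Big[(1-s\I_{y\in U})F(\delta_z+I^z,\delta_z+I_D^z)
\notag\\
&\hspace{45mm}+s\I_{y\in U}F(I,\delta_z+I_D^z)\Big].\label{eq:first}
\end{align}
\end{lemma}

\begin{proof}
Stabilize $\eta$ with no marks on $D$, and let $n$ be the number of topplings
at $y$. Let $z=\xi_{y,n+1}$, and let $\tau''$ be $\tau$ with this arrow deleted
and all marks unchanged. The arrow has not been read, so $z$ and $\tau''$ are
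independent and $\tau''$ is distributed as $\tau$. Since $u_\Lambda(y)\le n$,
we have $I(\tau)=I(\tau'')$. Now add the particle at $y$. It jumps to $z$, and
the stabilization continues with the instructions of $\tau''$. The shift of
indices at $y$ does not matter, as $y$ has no marks. Hence
$I_D^y(\tau)=\delta_z+I_D^z(\tau'')$, which gives~\eqref{eq:last}.

For~\eqref{eq:first}, let $z=\xi_{y,1}$ and $\tau'=\Theta_{\delta_y}\tau$. A
function $v$ with $v(y)\ge1$ is stable for $(\eta+\delta_y,\tau)$ if and only
if $v-\delta_y$ is stable for $(\eta+\delta_z,\tau')$. Thus
$I_D^y(\tau)=\delta_z+I_D^z(\tau')$ always, and
$I^y(\tau)=\delta_z+I^z(\tau')$ unless $y$ never topples. The latter happens
exactly when $\omega_{y,0}=1$ and $y\in U$, and then $I^y(\tau)=I(\tau')$.
Finally, the event $y\in U$ does not depend on the instructions at $y$, and
$\omega_{y,0},z,\tau'$ are independent.
\end{proof}

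We return to infinite volume. Let $\vartheta=\Pb[\eta(\o)+J_u(\o)=0]$ be the
probability that the origin is never visited. For $\lambda=\infty$, the
following is~\cite[Lemma~4]{CRS14}.

\begin{lemma}\label{lem:unvisited}
Suppose the system fixates. Then $\vartheta>0$ in each of these cases:
{\rm(i)} $d\ge2$, the walk is transient and $\Pb[\eta(\o)=0]>0$;
{\rm(ii)} $d=1$ and $\mu<1$.
\end{lemma}

\begin{proof}
(i) There is a finite list $(y_i,k_i)$ such that, with positive probability,
$\eta(\o)=0$ and the used arrows pointing to $\o$ are exactly the
$\xi_{y_i,k_i}$. Delete these arrows and the marks $\omega_{y_i,k_i-1}$, which
preserves the law of $\tau$. On the above event, let $v=u-\sum_i\delta_{y_i}$
off $\o$ and $v(\o)=0$. For the new instructions, $v$ is stable for
$\eta-\sum_i\delta_{y_i}$, and $\eta(\o)=J_v(\o)=0$. So the event $\mathcal A$
that such a $v$ exists has positive probability.

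Given a large finite $\Lambda$, let $\ell$ be the odometer of walks that follow
the arrows from the $y_i$ out of $\Lambda$. If they avoid $\o$ and $\mathcal A$
occurs for $\Theta_\ell\tau$, then $\o\in U$ by~\eqref{eq:shift}. Hence
$\vartheta\ge\Pb[\mathcal A]\prod_i\Pb_{y_i}[\text{the walk never hits }\o]$.
Each factor is positive. Indeed, the walk has two non-parallel steps, so it can
go far away along a ray that misses $\o$, and from there it is unlikely to
hit~$\o$.

(ii) For large $n$ and $m$, with positive probability $u\le m$ on $[1,n]$ and
$u(0)+u(n+1)+\sum_{x=1}^n\eta(x)<n$. Set $\omega_{x,k}=1$ for $x\in[1,n]$ and
$k\le m$. This finite modification does not increase $u$. Afterwards every
visited site of $[1,n]$ keeps a particle, so some site is unvisited.
\end{proof}

\section{Critical behavior of biased walks}
\label{s:biased}

Let $\Lambda_N=[1,N]^d$, and let $S_N$ be the number of particles retained in
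$\Lambda_N$ when it starts with one active particle per site. By~\cite{LL24},
$S_N$ is distributed as the number of particles in the stationary state of the
driven-dissipative chain.

\begin{theorem}\label{thm:biased}
Let the walk be biased, $d\ge1$, and $\eta$ ergodic. Then the ARW fixates if
and only if $\mu<\mu_c$. In that case $\vartheta\le C(\mu_c-\mu)$, with
$C=C(p,\lambda)$. Moreover, $S_N/N^d\to\mu_c$ in probability.
\end{theorem}

The theorem follows from two opposite bounds on $\E S_N$.

\begin{proposition}\label{prop:lower}
If the system fixates, then $N^{-d}R[\eta]\to\mu$ in $L^1$ for
$\Lambda=\Lambda_N$, and $\liminf N^{-d}\E S_N\ge\mu+c\vartheta$ with
$c=c(p,\lambda)>0$.
\end{proposition}

\begin{proposition}\label{prop:upper}
If the system does not fixate, then $\limsup N^{-d}\E S_N\le\mu$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:biased}]
Applying the propositions to Poisson states on either side of $\mu_c$ gives
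$N^{-d}\E S_N\to\mu_c$. Hence every fixating state satisfies
$\mu+c\vartheta\le\mu_c$. Also $\vartheta>0$ by Lemma~\ref{lem:unvisited},
because $\mu\le\mu_c<1$. This proves the first two assertions.

In $\eta\vee1$ the surplus particles can walk out of $\Lambda_N$ by legal
topplings, so $R[\eta\vee1]$ is distributed as $S_N$. By Lemma~\ref{lem:add},
$S_N$ dominates $R[\eta]$. Thus $\Pb[S_N<(\mu_c-\eps)N^d]\to0$ for all
$\eps>0$. Together with the convergence of the mean, this gives convergence in
probability.
\end{proof}

By symmetry of the lattice, we assume that all coordinates of the drift are
non-negative and that the first one is positive.

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $\Lambda=\Lambda_N$. The odometer $u_\Lambda(x)$ is at most the number
$Z_x$ of visits to $x$ by independent walks started from $\eta$ and stopped
outside $\Lambda$. Given $\eta$, the mean of $Z_x$ is
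$m_x=\sum_y\eta(y)G_\Lambda(y,x)$, where $G_\Lambda$ is the Green function, and
its variance is at most $Cm_x$. The drift gives $\sum_yG_\Lambda(y,x)\le CN$.
So the variables $m_x/N$, and hence the $Z_x/N$, are uniformly integrable.
Since also $u_\Lambda(x)\le u(x)<\infty$, we get $\max_x\E u_\Lambda(x)=o(N)$.
Summing over the boundary, the mean number of exits is $o(N^d)$. The first claim
follows from the ergodic theorem.

Now pass from $\eta$ to $\eta\vee1$ by filling the empty sites one at a time,
in decreasing order of the first coordinate. Condition on $\eta$. Let $\zeta$
be the configuration just before the empty site $x$ is filled. Then $\zeta\ge1$
on $D=\{y\in\Lambda:y_1>x_1\}$. We use Lemma~\ref{lem:exch} with $\zeta$ in
place of $\eta$. Let
\[
\Delta_y=\out(\delta_y+I^y)-\out(I)\ge0
\]
be the number of exits caused by a particle added at $y$. We have $\Delta_y=1$
off $\Lambda$, and $\E\Delta_y\le1$ by Lemma~\ref{lem:add}.
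By~\eqref{eq:first},
$\E\Delta_x=\sum_zp(z-x)\E[(1-s\I_{x\in U})\Delta_z]$. Therefore
\begin{equation}\label{eq:gain}
\E R[\zeta+\delta_x]-\E R[\zeta]=1-\E\Delta_x
\ge s\,p(e_1)\,\E[\I_{x\in U}\Delta_{x+e_1}]\ge s\,p(e_1)\,\varphi(x+e_1),
\end{equation}
where $\varphi(y)=\E[\Delta_y\I\{I_D^y(x)=0\}]$.

No site of $D$ is in $U$. Subtracting~\eqref{eq:last} from~\eqref{eq:first},
with $F(f,g)=\out(f)\I\{g(x)=0\}$, we get
\[
\varphi(y)=\sum_{z\ne x}p(z-y)\varphi(z),\qquad y\in D.
\]
Moreover $\varphi\ge0$, and $\varphi=\Pb[I[\zeta,D](x)=0]$ off $\Lambda$. A walk
from $x+e_1$ stays in $\{y_1>x_1\}$ forever with positive probability, so
$\varphi(x+e_1)\ge c\,\Pb[I[\zeta,D](x)=0]$.

Let $D'=\{y\in\Lambda\setminus\{x\}:y_1\ge x_1\}$. By Lemma~\ref{lem:add},
$I[\zeta,D]\le I[\eta+2\I_{D'}]\le\Xi+I'$. The probabilities of hitting $x$
from the sites $y\ne x$ with $y_1\ge x_1$ are each less than $1$, and they are
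summable because of the drift. Hence $\Pb[\Xi(x)=0]\ge c$, and the gain
in~\eqref{eq:gain} is at least $c\,\Pb[I[\eta](x)=0\mid\eta]$. Summing over the
empty sites and averaging, $\E S_N\ge\E R[\eta]+c\vartheta N^d$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Tile $\Lambda=\Lambda_{nK}$ by translates of $\Lambda_K$, called cells, in
lexicographic order. The \emph{core} $B_j$ of the $j$-th cell consists of its
sites at distance more than $K^{3/4}$ from its complement. In \emph{system $j$}
we set all marks outside $B_1\cup\dots\cup B_j$ to $0$. Let $R_j$ be the number
of particles that this system retains. Then $0=R_0\le R_1\le\cdots$, and
$\E R_j\le\mu|\Lambda|$.

Call a walk started in $B_j$ \emph{good} if, after leaving its cell, it never
enters $B_1\cup\dots\cup B_j$. With probability at least $1-Ce^{-c\sqrt K}$, no
coordinate falls $K^{3/4}$ below an earlier value during the first $CK$ steps,
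and from then on the first coordinate exceeds its initial value by more than
$K$. Such a walk is good. Put $\eps_K=CK^de^{-c\sqrt K}$.

To compare systems $j-1$ and $j$, first stabilize system $j$ with all marks on
$B_j$ replaced by $1$. These topplings are legal for both systems. Afterwards
only sites of $B_j$ can be unstable, each holds at most one particle, and their
true marks are unread.

In system $j-1$ these particles now walk off. Except with probability $\eps_K$
all the walks are good, and the earlier cores are not disturbed. In system $j$
we first stabilize the cell. The particles that leave it are among those that
would leave if it had no marks. So, except with probability $\eps_K$, they then
walk off without entering $B_1\cup\dots\cup B_j$. Outside these two exceptional
events, $R_j-R_{j-1}$ is the number of particles retained by the cell. If $B_j$
was full after the first stage, this number has mean at least
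$\E S_K-CK^{d-1/4}$, by the first part of Lemma~\ref{lem:add} with $D$ the cell
minus its core.

Suppose instead that some $x\in B_j$ is empty after the first stage. Then $x$
has not toppled yet. If the walks are good, its odometer in system $j-1$ is at
most the number of visits to $x$ by $K^d$ transient walks. But this odometer is
at least $u_\Lambda(x)$, which tends to infinity in probability with the
distance from $x$ to $\Lambda^c$. So, as $n\to\infty$, for all but a vanishing
fraction of the cells, $B_j$ is full with probability at least $1-2\eps_K$.
Summing the non-negative increments $R_j-R_{j-1}$ yields
\[
\mu K^d\ge\E S_K-CK^{d-1/4}-4K^d\eps_K .
\]
Now let $K\to\infty$.
\end{proof}

\section{Critical behavior of symmetric walks}
\label{s:sym}

From now on the walk is symmetric. We write $Q_L=[-L,L]^d\cap\Z^d$.

\begin{theorem}\label{thm:sym}
Let $d\ne4$. Let $\eta$ be i.i.d.\ and non-constant, with all moments finite.
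Then the ARW fixates if and only if $\mu<\mu_c$.
\end{theorem}

The proof has two ingredients. The first turns a bound in finite boxes into a
bound on $\mu_c$. It is proved in Section~\ref{s:criterion}.

\begin{proposition}\label{prop:crit}
Let $0<b\le\frac32$ and $b\ge2-\frac d2$. Let $\eta_n$ be i.i.d.\
configurations with densities $\rho_n\le2$, such that each moment of
$\eta_n(\o)$ is bounded in $n$. Let $L_n\to\infty$ be powers of $2$. If the
variables $u_{Q_{2L_n}}[\eta_n](\o)$ are tight, then
\[
\mu_c\ge\rho_n-CL_n^{b-2}\qquad\text{for all large }n,
\]
where $C$ depends only on $p$, $b$ and the moment bounds.
\end{proposition}

The second concerns one added particle. Lemma~\ref{lem:add} shows that on
average it causes $O(L^2)$ new sites of $Q_L$ to be visited. We need a smaller
power.

\begin{proposition}\label{prop:one}
Let $d\ge5$ and $\Lambda=Q_L$. For every deterministic $\eta\ge0$ and every
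$x\in\Lambda$,
\[
\E\big|U[\eta]\setminus U[\eta+\delta_x]\big|\le C(p,\lambda)\,L^{15/8}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
Suppose the system fixates, so that $\mu\le1$. We must show that $\mu<\mu_c$.
Let $L$ run over large powers of $2$.

\emph{Case $d\le3$.} Choose two values $i<j$ that $\eta(\o)$ takes with
positive probability, and fix $A>0$. Define the law of $\eta_L(\o)$ by moving
probability $AL^{-d/2}/(j-i)$ from $i$ to $j$. Its mean is $\mu+AL^{-d/2}$, and
its $m$-th moment is at most $\E\eta(\o)^m+j^m$ whatever $A$ is. The likelihood
ratio of $\eta_L$ to $\eta$ on $Q_{2L}$ has second moment at most
$(1+CA^2L^{-d})^{|Q_{2L}|}$, which is bounded in $L$. By Cauchy--Schwarz,
$u_{Q_{2L}}[\eta_L](\o)$ is tight. Proposition~\ref{prop:crit} with
$b=2-\frac d2$ gives $\mu_c\ge\mu+(A-C)L^{-d/2}$ for large $L$, where $C$ does
not depend on $A$. Take $A>C$.

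\emph{Case $d\ge5$.} Obtain $\eta_L$ from $\eta$ by adding a particle at each
site independently with probability $L^{-19/10}$. Let $\Lambda=Q_{4L}$. Adding
the particles one at a time, Proposition~\ref{prop:one} gives
$\E|U[\eta]\setminus U[\eta_L]|=o(L^d)$.

Since $\eta$ is non-constant and $\mu\le1$, Lemma~\ref{lem:unvisited} gives
$\vartheta>0$. Let $\eps>0$. By ergodicity there is $r$ such that, with
probability at least $1-\eps$, the box $Q_r$ contains a site that $\eta$ never
visits. So for large $L$ there is $x\in Q_{2L}$ such that $x+Q_r$ meets
$U[\eta_L]$ with probability at least $1-2\eps$. A site that receives $k$
particles topples at least $k-1$ times. By the law of large numbers for the
arrows in $x+Q_r$, there is thus $M=M(r,\eps)$ such that, outside an event of
probability $\eps$, more than $M$ topplings at $x$ force all of $x+Q_r$ to be
visited. Hence $\Pb[u_\Lambda[\eta_L](x)>M]\le3\eps$.

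As $x+Q_{2L}\subseteq\Lambda$, the variables $u_{Q_{2L}}[\eta_L](\o)$ are
tight. Proposition~\ref{prop:crit} with $b=\frac1{20}$ gives
$\mu_c\ge\mu+L^{-19/10}-CL^{-39/20}$, which exceeds $\mu$ for large $L$.
\end{proof}

The idea behind Proposition~\ref{prop:one} is that the added particle travels
like a random walk, which may fall asleep whenever it meets an unvisited site.
The difficulty is that its own motion changes the set of unvisited sites. We
control this change by removing the marks along the walk. For $d\ge5$ the
removal has little effect on the local density of unvisited sites.

\begin{proof}[Proof of Proposition~\ref{prop:one}]
\emph{Step 1: a random walk bound.}
Let $X$ be a walk from $x$, independent of $\tau$, and let $T$ be its exit time
from $\Lambda$. For $t\le T$ put
\[
\ell_t=\sum_{r=1}^t\delta_{X_r},\qquad D_t=\{X_0,\dots,X_{t-1}\},\qquad
V_t=\ell_t+I_{D_t}^{X_t}.
\]
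Define two increasing functions of a field $f$ by
\[
\Phi(f)=\#\{y\in\Lambda:\eta(y)+f(y)\ge1\},\qquad
W_t(f)=(1-s)^{\#\{1\le r<t\,:\,\eta(X_r)+f(X_r)\le1\}}.
\]
Let $\Delta_t=\Phi(\ell_t+I^{X_t})-\Phi(\ell_t+I)\ge0$. Then $\Delta_T=0$, and
the quantity to be bounded is at most $1+\E\Delta_0$.

Condition on $X_0,\dots,X_t$, with $t<T$. Replacing $D_t$ by $D_{t+1}$ can only
increase $V_t$. After doing so, we apply Lemma~\ref{lem:exch} with $y=X_t$,
$D=D_{t+1}$ and $F(f,g)=\Phi(\ell_t+f)W_t(\ell_t+g)$, letting $X_{t+1}$ play the
role of $z$. Subtracting~\eqref{eq:last} from~\eqref{eq:first},
\[
\E[\Delta_tW_t(V_t)]\le
\E\Big[(1-s\I_{X_t\in U})\big(\Phi(\ell_{t+1}+I^{X_{t+1}})-\Phi(\ell_t+I)\big)W_t(V_{t+1})\Big].
\]
The difference of the two values of $\Phi$ lies between $0$ and
$\Delta_{t+1}+\I_{X_{t+1}\in U}$. If $t\ge1$ and $\eta(X_t)+V_{t+1}(X_t)\le1$,
then $X_t\in U$, because $\ell_{t+1}(X_t)\ge1$. So
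$(1-s\I_{X_t\in U})W_t(V_{t+1})\le W_{t+1}(V_{t+1})$. Iterating, we get the
first inequality in
\begin{equation}\label{eq:walk}
\E\Delta_0\le\E\sum_{t=1}^T\I_{X_t\in U}W_t(V_t)
\le\E\sum_{t=1}^T\I_{X_t\in U}W_t(V_T).
\end{equation}
For the second, note that $U$ is a function of $I$. We can therefore pass from
$V_t$ to $V_T$ by alternately enlarging $D$ and applying~\eqref{eq:last}.

\emph{Step 2: clean times.}
Given $X$, Lemma~\ref{lem:add} yields
\[
I\le I[\eta,D_T]\le\Xi+I',\qquad\text{and so}\qquad V_T\le\ell_T+\Xi+I',
\]
where $\Xi$ comes from one walk for each site of $D_T$. Extend $X$ to a
two-sided infinite walk. With additional randomness, we may regard the walks of
$\Xi$ as initial pieces of some of the walks $X_r+Y^r$, $r\in\Z$, where the
$Y^r$ are i.i.d.\ walks from $\o$, independent of $X$. Let
$U'=\{y\in\Lambda:\eta(y)+I'(y)=0\}$. Then $U'$ has the law of $U$ and is
independent of $(X,Y)$, while $U$ is independent of $X$.

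Call a time $r$ \emph{clean} if $X_{r'}+Y^{r'}_j\ne X_r$ for all
$(r',j)\ne(r,0)$. Let $c_0$ be the probability of this event. The transition
kernel $P$ of the walk satisfies $P^n(y,z)\le Cn^{-d/2}$, and for $d\ge5$ and
$m\ge1$,
\begin{equation}\label{eq:bubble}
\sum_{i\in\Z}\sum_{j\ge0}(m+|i|+j)^{-d/2}\le Cm^{-1/2}.
\end{equation}
With positive probability $X$ visits $X_r$ only once. Given $X$, the walks
$X_{r'}+Y^{r'}$ hit $X_r$ at a positive time independently. The probabilities
of these events are less than $1$, and they are a.s.\ summable
by~\eqref{eq:bubble}. Hence $c_0>0$.

Let $n_t$ count the times $1\le r\le t$ with $X_r\in U$. Let $n'_t$ count the
clean times $1\le r\le t$ with $X_r\in U'$. Then
$W_t(V_T)\le(1-s)^{n'_{t-1}}$. Put $N=\lceil L^2\log^2(2L)\rceil$ and
$\mathcal E=\max_{t\le N}(c_0n_t-n'_t)^+$. Since $\E[T;T>N]\le C$, we obtain
from~\eqref{eq:walk} that
\[
\E\Delta_0\le C+\E\sum_{i\ge0}(1-s)^{(c_0i-\mathcal E)^+}\le C+\E\mathcal E/c_0 .
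\]
As $N^{11/12}\le CL^{15/8}$, it remains to prove that
$\E\mathcal E\le CN^{11/12}$.

\emph{Step 3: averaging.}
Let $m=\lceil N^{1/2}\rceil$ and $\beta=\lceil N^{1/6}\rceil$. Let $\chi_r$ be
either the constant $1$ or the indicator that $r$ is clean. We claim that for
every deterministic set $A$,
\begin{equation}\label{eq:avg}
\E\max_{t\le N}\Big|\sum_{r=1}^t\chi_r\I_A(X_r)
-\E[\chi_0]\sum_{r=1}^tP^m\I_A(X_r)\Big|\le CN^{11/12}.
\end{equation}
Define $\tilde\chi_r$ like $\chi_r$, but using only the indices
$|r'-r|\le\beta$. By~\eqref{eq:bubble}, replacing $\chi$ by $\tilde\chi$ costs
$CN\beta^{-1/2}$. Let $\mathcal F_r$ be generated by the $X_{r'}$ and $Y^{r'}$
with $r'\le r$. The increment $X_{r-\beta}-X_{r-m}$ is independent of
$\mathcal F_{r-m}$ and of $(\tilde\chi_r,X_r-X_{r-\beta})$. Its translates by
two possible values of $X_r-X_{r-\beta}$ are within $C\beta m^{-1/2}$ in total
variation. So for $r>m$,
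\[
\E[\tilde\chi_r\I_A(X_r)\mid\mathcal F_{r-m}]
=\E[\tilde\chi_0]\,P^m\I_A(X_{r-m})+O(\beta m^{-1/2}).
\]
The variable $\tilde\chi_r\I_A(X_r)$ is $\mathcal F_{r+\beta}$-measurable. Its
deviations from this conditional mean are therefore martingale differences
along each residue class modulo $2m$. By Doob's inequality they contribute at
most $C\sqrt{mN}$. Shifting the index by $m$ costs $Cm$. All these errors are
$O(N^{11/12})$, which proves~\eqref{eq:avg}.

Apply~\eqref{eq:avg} with $A=U$ and $\chi=1$, and then with $A=U'$ and the
clean times. The independence noted in Step~2 allows this, and we get
\[
\E\mathcal E\le CN^{11/12}+\sum_{r=1}^N\E\,P^m\I_{U\setminus U'}(X_r).
\]
Given $X$, the sets $U$ and $U'$ have the same law. Also $\Xi>0$ on
$U'\setminus U$, since $I\le\Xi+I'$. Thus for each site $y$,
\[
\Pb[y\in U\setminus U'\mid X]=\Pb[y\in U'\setminus U\mid X]
\le\sum_{r'\in\Z}\sum_{j\ge1}P^j(X_{r'},y).
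\]
By~\eqref{eq:bubble}, $\E\,P^m\I_{U\setminus U'}(X_r)\le Cm^{-1/2}$. The sum
over $r$ is at most $CN^{3/4}$, and the proof is complete.
\end{proof}

\section{A finite-size criterion for fixation}
\label{s:criterion}

Here we prove Proposition~\ref{prop:crit}. We first show that a tight odometer
is at most $CL^b$ on the whole of $Q_L$. We then lower the density slightly and
glue many such boxes together. Taking minima of local supersolutions is an idea
from interface pinning~\cite{DDS11}. A multi-scale scheme that loses a little
density at each scale was used for the ARW in~\cite{ST17}. The comparison of an
odometer with a potential plus a martingale appears, for $\lambda=\infty$,
in~\cite{BP26}.

Let $\Lap f=Pf-f$, and note that $\Lap|x|^2=1$. Let $G$ be the Green function
of a translate $Q$ of $Q_L$. The bounds on $G(x,x)$ are $CL$ for $d=1$,
$C\log(2L)$ for $d=2$, and $C$ for $d\ge3$, so in all cases
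$G(x,x)\le CL^{2b/3}$. The \emph{corrector} of $\eta$ on $Q$ at density $\rho$
is $\psi=G(\eta-\rho)$. It solves $-\Lap\psi=\eta-\rho$ on $Q$ and vanishes
outside.

\begin{lemma}\label{lem:corr}
If $\eta$ is i.i.d.\ with mean $\rho$, then
$\E\|\psi\|_\infty^m\le CL^{bm}$ for every $m\ge1$. The constant depends only
on $p,b,m$ and bounds on the moments of $\eta(\o)$.
\end{lemma}

\begin{proof}
We may take $m$ large. By the Marcinkiewicz--Zygmund inequality, the $L^m$ norm
of $\sum_ya_y(\eta(y)-\rho)$ is at most $C\|a\|_2$. For $d\ge4$ we have
$\sum_yG(x,y)^2\le C\log(2L)$, and summing over $x$ suffices once $m>d/b$. For
$d\le3$, expansion in the sine basis gives
\[
\sum_y(G(x,y)-G(x',y))^2
\le CL^{4-d}\sum_{k\in\Z^d\setminus\{\o\}}\frac{(1\wedge|k||x-x'|/L)^2}{|k|^4}
\le CL^{4-d}\Big(\frac{|x-x'|}L\Big)^{1/2}.
\]
Since $\psi=0$ on $\partial Q$, Kolmogorov's chaining argument concludes once
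$m>4d$.
\end{proof}

We say that $\Pp(\rho,L,h)$ holds if there is a deterministic configuration
$\eta'\ge0$ on $Q_L$ whose corrector at density $\rho$ satisfies
$\|\psi\|_\infty\le h$, and such that
\[
\Pb\big[\max u_{Q_L}[\eta']\le h\big]\ge\tfrac12 .
\]
The next lemma boosts this probability, and transfers the property to other
configurations and boundary values.

\begin{lemma}[Barriers]\label{lem:barrier}
Assume $\Pp(\rho,L,h)$ with $h\ge1$. Let $Q$ be a translate of $Q_L$, let
$\eta$ be deterministic, let $k\ge1$ be an integer and let $F\ge kh$. Let
$f:Q\cup\partial Q\to[0,F]$ satisfy $-\Lap f=\eta-\rho$ on $Q$. Then, except
with probability
\[
2^{-k}+2k|Q|\exp\big(-ch^2F^{-1}L^{-2b/3}\big),
\]
there is a function $v$, stable on $Q$ for $\eta$, with $f\le v\le f+8kh$ on
$Q\cup\partial Q$.
\end{lemma}

\begin{proof}
Translate $\eta'$ and its corrector $\psi$ to $Q$. For $1\le i\le k$ let
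$f_i=f-\psi+4ih+\theta_i$, where $\theta_i$ is harmonic on $Q$, takes values in
$[0,1]$, and makes $f_i$ an integer on $\partial Q$. Then
$-\Lap f_i=\eta-\eta'$, $f+3h\le f_i\le f+6kh$ and $f_{i+1}\ge f_i+3h$.

Start from the signed configuration $\eta-\eta'$. Topple each $y\in\partial Q$
exactly $f_i(y)$ times. Then, ignoring the marks, topple sites of $Q$ with a
positive number of particles until there are none. Call the final odometer
$\ell_i$. It is increasing in $i$. We first show that it is close to $f_i$.

Let $\ell$ be the current odometer during this procedure, and put
$M=G(J_\ell-P\ell)$. A toppling at $z$ with arrow $\xi$ changes $M(x)$ by
$G(x,\xi)-\E G(x,\xi)$. So $M(x)$ is a martingale, and the variance of this
increment is at most $\sum_yp(y-z)(G(x,y)-G(x,z))^2$. These bounds sum over $z$
to $2G(x,x)$. Stop the procedure if some site topples more than $8F$ times.
Up to then, the total conditional variance is at most $CFG(x,x)$, and the
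increments are at most $C\sqrt{G(x,x)}$. By Freedman's
inequality~\cite{Fre75}, we have $\|M\|_\infty<h$ throughout, except with
probability $2|Q|\exp(-ch^2F^{-1}L^{-2b/3})$.

Assume this bound. After the boundary topplings, $w=\ell-f_i-M$ vanishes on
$\partial Q$, and the current signed configuration on $Q$ equals $\Lap w$. A
site with $w>0$ has already toppled, so $\Lap w\ge0$ there. By the maximum
principle $w\le0$. Thus $\ell<f_i+h\le8F$, and the procedure is never stopped.
At the end $\Lap w\le0$, so also $w\ge0$. We conclude that $|\ell_i-f_i|<h$.

Let $v_i$ be the odometer $u_Q[\eta']$ for the instructions
$\Theta_{\ell_i}\tau$. By~\eqref{eq:shift}, $\ell_i+v_i$ is stable on $Q$ for
$\eta$. Say that attempt $i$ fails if $\max v_i>h$. Consider the event that,
for all $j<i$, attempt $j$ fails and $\ell_{j+1}>\ell_j+h$ on $Q$. This event
is determined by the instructions that $\Theta_{\ell_i}$ deletes. Given it,
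attempt $i$ fails with probability at most $\frac12$. Hence the probability
that all attempts fail while $|\ell_i-f_i|<h$ for all $i$ is at most $2^{-k}$.
A successful attempt gives $v=\ell_i+v_i$.
\end{proof}

We now work under the hypotheses of Proposition~\ref{prop:crit}. By
Lemma~\ref{lem:corr}, fix an integer $C_0\ge2$ such that
\begin{equation}\label{eq:C0}
\Pb\big[\|\psi\|_\infty\le C_0L^b/16\big]\ge\tfrac12
\end{equation}
on every $Q_L$, for each $\eta_n$ and for each Poisson state of density at most
$2$. It depends only on $p$, $b$ and the moment bounds. For $r$ a power of $2$,
let $a_n(r)$ be the least integer $a\ge C_0$ such that $\Pp(\rho_n,w,aw^b)$
holds for all powers of two $w\le r$.

\begin{lemma}\label{lem:improve}
For each $0<\eps\le\frac1{10}$ there is $r_0$ such that
$\Pp\big(\rho_n,r,\max\{C_0,\eps a_n(r)\}r^b\big)$ holds for all $n$ and all
powers of two $r\in[r_0,L_n]$.
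\end{lemma}

\begin{lemma}\label{lem:glue}
There is $C_1=C_1(p,b,C_0)$ such that, for large $L$ and all $\rho\le2$, the
property $\Pp(\rho,L,C_0L^b)$ implies $\mu_c\ge\rho-C_1L^{b-2}$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:crit}]
Lemma~\ref{lem:improve} with $\eps=\frac1{10}$ gives
$a_n(r)\le\max\{a_n(r/2),\lceil a_n(r)/10\rceil\}$ for $r_0\le r\le L_n$. Hence
$a_n(r)=a_n(r/2)$ in this range. For $r\le r_0$, the choice $\eta'=0$ bounds
$a_n(r)$ uniformly in $n$. So $a^*=\sup_na_n(L_n)$ is finite. Using the lemma
again, with $\eps=1/(10a^*)$, we get $\Pp(\rho_n,L_n,C_0L_n^b)$ for large $n$.
Lemma~\ref{lem:glue} finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:improve}]
Write $H=a_n(r)r^b$ and $u=u_{Q_r}[\eta_n]$. It is enough to show that
$\Pb[\max u>\eps H]\le\eps$ for large $r$, uniformly in $n$. Indeed, Markov's
inequality and~\eqref{eq:C0} then provide a realization $\eta'$ of $\eta_n$
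with both required properties. The argument imitates the mean value inequality
for subharmonic functions.

By Lemma~\ref{lem:corr}, $\|\psi\|_\infty/H$ is tight. Condition on $\eta_n$,
and apply Lemma~\ref{lem:barrier} on $Q_r$ with $f=\psi+\|\psi\|_\infty$, $h=H$
and a large fixed $k$. We obtain $A=A(\eps)\ge1$ such that, for large $r$,
\begin{equation}\label{eq:apriori}
\max u\le F:=AH\qquad\text{with probability at least }1-\eps/4 .
\end{equation}

A \emph{$j$-cell} is a dyadic cube of side $w_j=2^{-j}r$. Let $j_0$ be a large
constant, and let $j_0\le j<\log_2r$. There are at most $C2^{dj}$ $j$-cells
$\Gamma$ that meet $Q_r$. For each of them fix a corner $x_\Gamma$, and put
$Q^\Gamma=x_\Gamma+Q_{R_j}$, where $R_j$ is the power of $2$ in
$[j^2w_j,2j^2w_j)$. Let $\psi_\Gamma$ be the corrector of $\eta_n$ on
$Q^\Gamma$. By Lemma~\ref{lem:corr} with $m>d/b$, all these correctors satisfy
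$\|\psi_\Gamma\|_\infty\le Fj^{-2}$, except with probability
\[
\sum_{j\ge j_0}C2^{dj}\big(j^{2+2b}2^{-bj}\big)^m\le\eps/4 .
\]

A \emph{datum} for $\Gamma$ is a function
$g:\partial Q^\Gamma\to[0,F]\cap Fj^{-2}\Z$ that is constant on each
$(j+1)$-cell. There are at most $(j^2+1)^{Cj^{2d}}\le2^{j^{2d+1}}$ data. Let
$\hat g$ be the harmonic extension of $g$. For every $\Gamma$ and $g$, apply
Lemma~\ref{lem:barrier} on $Q^\Gamma$ with
\[
f=\hat g+\psi_\Gamma+Fj^{-2}\in[0,3F],\qquad k=j^{2d+2},\qquad h=Fj^{-2}/k .
\]
This is allowed for large $j_0$, since then $R_j\le r$ and
$h\ge H(R_j/r)^b=a_n(r)R_j^b$. The probability that any of these barriers is
missing is at most
\[
\sum_{j_0\le j<\log_2r}C2^{dj+j^{2d+1}}
\Big(2^{-j^{2d+2}}+j^{2d+2}r^d\exp\big(-cr^{b/3}j^{-4d-8}\big)\Big).
\]
This is at most $\eps/4$ if first $j_0$ and then $r$ are large.

Assume that~\eqref{eq:apriori} and the corrector bounds hold, and that all the
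barriers exist. Let $m(\Gamma)=\max_\Gamma u$. For a $j$-cell $\Gamma$, take
the datum whose value on each $(j+1)$-cell $\Gamma'$ is $m(\Gamma')$ rounded
up. By~\eqref{eq:comp}, $u\le\hat g+10Fj^{-2}$ on $Q^\Gamma$. The difference
estimate for harmonic functions~\cite[Section~6.3]{LL10} gives
$|\hat g-\hat g(x_\Gamma)|\le CFw_j/R_j$ on $\Gamma$. Therefore
\[
m(\Gamma)\le\sum_{\Gamma'}\pi(\Gamma,\Gamma')\,m(\Gamma')+CFj^{-2},
\]
where $\pi(\Gamma,\Gamma')$ is the probability that a walk from $x_\Gamma$
exits $Q^\Gamma$ in $\Gamma'$. For cells that miss $Q_r$ this inequality is
trivial. Iterating down to single sites, each $j_0$-cell satisfies
\[
m(\Gamma)\le\sum_y\nu_\Gamma(y)\,(u(y)\wedge F)+CF/j_0
\]
for a deterministic probability measure $\nu_\Gamma$. We take $j_0$ so large
that $CF/j_0\le\eps H/2$.

Each $u(y)$ is stochastically dominated by $u_{Q_{2L_n}}[\eta_n](\o)$, and
$F\ge r^b$. By tightness, $\E[u(y)\wedge F]/F\to0$ as $r\to\infty$, uniformly
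in $y$ and $n$. The number of $j_0$-cells meeting $Q_r$ is bounded in $r$. So
for large $r$, except with probability $\eps/4$, all the sums above are at most
$\eps H/2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:glue}]
For $K\ge3$, choose at most $CK^d$ \emph{centers} in $Q_{KL}$ such that each
site of $Q_{KL}$ is within Euclidean distance $L/2$ of one of them. Fix
integers $K$ and $k$ with $CK^d2^{-k}\le\frac14$ and $32k\le K^b$. Put
$h=C_0L^b$ and $a=16khL^{-2}$. We claim that, for large $L$ and
$a\le\rho\le2$,
\begin{equation}\label{eq:step}
\Pp(\rho,L,C_0L^b)\quad\Longrightarrow\quad\Pp(\rho-a,KL,C_0(KL)^b).
\end{equation}

By~\eqref{eq:C0} there is a configuration $\eta$ whose corrector $\psi$ on
$Q_{2KL}$ at density $\rho-a$ satisfies
$\|\psi\|_\infty\le h':=C_0(KL)^b/4$. Its corrector on $Q_{KL}$ is then bounded
by $2h'$. For each center $y$, apply Lemma~\ref{lem:barrier} on $y+Q_L$ with
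\[
f_y(x)=\psi(x)+h'+a|x-y|^2,
\]
which satisfies $-\Lap f_y=\eta-\rho$ and $0\le f_y\le Ch$. For large $L$, all
the barriers $v_y$ exist with probability at least $\frac12$.

On this event let $v(x)=\min\{v_y(x):x\in y+Q_L\}$ on $Q_{KL}$, and $v=0$
outside. The nearest center shows that
$v\le\psi+h'+aL^2/4+8kh\le\psi+h'+aL^2$. On the other hand,
$v_y\ge\psi+h'+aL^2$ on the boundary of $y+Q_L$. So $v\le v_y$ both on $y+Q_L$
and on its boundary. At a site where $v_y$ attains the minimum we thus have
$J_v\le J_{v_y}$, and $v$ is stable there. Hence
$u_{Q_{KL}}[\eta]\le v\le2h'+16kh\le C_0(KL)^b$, which proves~\eqref{eq:step}.

Let $L_i=K^iL$, $\rho_0=\rho$ and $\rho_{i+1}=\rho_i-16kC_0L_i^{b-2}$. Then
$\rho_i$ decreases to $\rho_\infty=\rho-C_1L^{b-2}$, which we may assume is
positive. By~\eqref{eq:step}, $\Pp(\rho_i,L_i,C_0L_i^b)$ holds for all $i$. It
remains to show that a Poisson state $\eta$ of density
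$\rho'=\rho_\infty-\alpha$ fixates, for every $0<\alpha<\rho_\infty$.

Let $\psi_i$ be its corrector on $Q_{2L_i}$ at density $\rho'$, and let
$h_i=L_i^{7/4}$. By Lemma~\ref{lem:corr}, a.s.\ $\|\psi_i\|_\infty\le h_i$ for
all large $i$. For each $y\in Q_{2L_{i-1}}$, apply Lemma~\ref{lem:barrier} on
$y+Q_{L_i}$ with density $\rho_i$, with $h=h_i$, with $i^2$ attempts, and with
\[
f(x)=\psi_i(x)+h_i+(\rho_i-\rho')|x-y|^2\le CL_i^2 .
\]
Since $b\le\frac32$, the failure probabilities are summable over $y$ and $i$.
So a.s.\ there is $i_0$ such that all these barriers exist for $i>i_0$. Each is
at least $\alpha L_i^2$ on the boundary of its box. At its center it is at most
$(2+8i^2)h_i$, which is at most $\alpha L_{i-1}^2$ if $i_0$ is large.
By~\eqref{eq:comp}, for every finite $\Lambda$ and every $i>i_0$,
\[
u_\Lambda\le\alpha L_i^2\text{ on }Q_{2L_i}
\quad\Longrightarrow\quad
u_\Lambda\le\alpha L_{i-1}^2\text{ on }Q_{2L_{i-1}}.
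\]
The left side holds for large $i$, because $u_\Lambda$ is bounded. Descending
to $i_0$, we get $u_\Lambda(\o)\le\alpha L_{i_0}^2$ for all $\Lambda$. Thus
$u(\o)<\infty$, and the system fixates.
\end{proof}

We close with what is left of the conjecture on $\Z^d$.
Proposition~\ref{prop:crit} holds for $d=4$ as well. To settle that case it
would suffice to show that the odometer stays tight in $Q_L$ when the density
is raised by $L^{-2+\eps}$, for some $\eps>0$. Both of our methods just miss
this. Density fluctuations are only of order $L^{-2}$, and the sum
in~\eqref{eq:bubble} diverges logarithmically. For symmetric walks we have also
not treated general ergodic initial states, for which Lemma~\ref{lem:corr} can
fail.

\begin{thebibliography}{AGG10}

\bibitem[AGG10]{AGG10}
G.~Amir and O.~Gurel-Gurevich, \emph{On fixation of activated random walks},
Electron. Commun. Probab. 15 (2010), 119--123.

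\bibitem[BP26]{BP26}
A.~Bou-Rabee and C.~Panagiotis, \emph{Sharpness and critical scaling of
parking}, arXiv:2609.02820.

\bibitem[CR20]{CR20}
M.~Cabezas and L.~T. Rolla, \emph{Avalanches in critical activated random
walks}, arXiv:2008.05783.

\bibitem[CRS14]{CRS14}
M.~Cabezas, L.~T. Rolla, and V.~Sidoravicius, \emph{Non-equilibrium phase
transitions: activated random walks at criticality}, J. Stat. Phys. 155 (2014),
1112--1125.

\bibitem[DDS11]{DDS11}
N.~Dirr, P.~W. Dondl, and M.~Scheutzow, \emph{Pinning of interfaces in random
media}, Interfaces Free Bound. 13 (2011). arXiv:0911.4254.

\bibitem[For25]{For25}
N.~Forien, \emph{A new proof of superadditivity and of the density conjecture
for activated random walks on the line}, arXiv:2502.02579.

\bibitem[Fre75]{Fre75}
D.~A. Freedman, \emph{On tail probabilities for martingales}, Ann. Probab. 3
(1975), 100--118.

\bibitem[HJJ24]{HJJ24}
C.~Hoffman, T.~Johnson, and M.~Junge, \emph{The density conjecture for
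activated random walk}, arXiv:2406.01731.

\bibitem[JJM26]{JJM26}
T.~Johnson, M.~Junge, and J.~Meisel, \emph{Stationary activated random walk:
regularity, heavy tails, and remixing}, arXiv:2609.31843.

\bibitem[LL10]{LL10}
G.~F. Lawler and V.~Limic, \emph{Random Walk: A Modern Introduction}, Cambridge
University Press, 2010.

\bibitem[LL24]{LL24}
L.~Levine and F.~Liang, \emph{Exact sampling and fast mixing of activated
random walk}, Electron. J. Probab. 29 (2024).

\bibitem[RS12]{RS12}
L.~T. Rolla and V.~Sidoravicius, \emph{Absorbing-state phase transition for
driven-dissipative stochastic dynamics on $\Z$}, Invent. Math. 188 (2012),
127--150.

\bibitem[RSZ19]{RSZ19}
L.~T. Rolla, V.~Sidoravicius, and O.~Zindy, \emph{Universality and sharpness in
activated random walks}, Ann. Henri Poincar\'e 20 (2019). arXiv:1707.06081.

\bibitem[RT18]{RT18}
L.~T. Rolla and L.~Tournier, \emph{Non-fixation for biased activated random
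walks}, Ann. Inst. H. Poincar\'e Probab. Statist. 54 (2018). arXiv:1507.04732.

\bibitem[She10]{She10}
E.~Shellef, \emph{Nonfixation for activated random walks}, ALEA 7 (2010),
137--149.

\bibitem[ST17]{ST17}
V.~Sidoravicius and A.~Teixeira, \emph{Absorbing-state transition for
stochastic sandpiles and activated random walks}, Electron. J. Probab. 22
(2017).

\bibitem[Tag16]{Tag16}
L.~Taggi, \emph{Absorbing-state phase transition in biased activated random
walk}, Electron. J. Probab. 21 (2016). arXiv:1403.1986.

\end{thebibliography}

\end{document}
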